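# Quasi-isometric rigidity of filiform and generic nilpotent groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is conjectured that quasi-isometric simply connected nilpotent Lie groups are isomorphic. We prove this whenever one of the groups is filiform, that is, of maximal class. This settles the conjecture in dimension at most five. We also prove it for groups of any step defined by a few generic relations. The proofs use global Poincaré-type estimates on free nilpotent groups to turn the Maurer–Cartan form of a quasi-isometry into a constant form.

## 1. Introduction

All Lie groups in this paper are connected, simply connected and nilpotent, with left-invariant Riemannian metrics. Call $G$ *rigid* if every such group quasi-isometric to $G$ is isomorphic to $G$. The central conjecture on the large-scale geometry of these groups is that all of them are rigid [FM, Co].

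**Previous results.** Pansu [P1, P2] proved that the associated Carnot group $G_\infty$, which is the asymptotic cone of $G$, is a quasi-isometry invariant. Shalom [Sh] added the Betti numbers. Sauer [Sa] and Gotfredsen–Kyed [GK] added the real cohomology algebra. These invariants determine some individual groups [Am], and Dehn functions separate certain central products [LPT, GLP].

The conjecture has remained open already in dimension five [Co], for the pair
$$\mathfrak l_{5,7}:\ [e_1,e_i]=e_{i+1}\ (i=2,3,4),\qquad \mathfrak l_{5,6}:\ \text{the same brackets and }[e_2,e_3]=e_5 .$$

The preprint [Da] announces the whole conjecture, deducing it from the assertion that integrably measure equivalent nilpotent groups have isomorphic Malcev completions. That assertion contradicts the theorem of [DLT] that nilpotent groups with the same cone are integrably measure equivalent. We therefore regard the conjecture as open.

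**New results.** A group of dimension $n$ is *filiform* if it has step $n-1$. For $n\ge7$ filiform groups come in continuous families, yet they have at most two different cones.

**Theorem A.** *Every filiform group is rigid.*

**Corollary B.** *Every nilpotent Lie group of dimension at most five is rigid.*

**Theorem C.** *Let $\mathfrak g_\infty=\mathfrak v_1\oplus\dots\oplus\mathfrak v_s$. Assume that*

*(i) every bi-Lipschitz homeomorphism of $G_\infty$ is affine;*

*(ii) $\dim_{\mathbb C}[v,\mathfrak v_1\otimes\mathbb C]\ge2$ for all $k\le s/2$ and all nonzero $v\in\mathfrak v_k\otimes\mathbb C$.*

*Then $G$ is rigid.*

**Corollary D.** *Let $3\le r\le m-4$ and $s\ge3$. There is a nonempty Zariski open set $\Omega\subset(\Lambda^2\mathbb R^m)^r$ with the following property. Let $\mathfrak g$ be the quotient of the free $s$-step nilpotent Lie algebra on $m$ generators by $r$ relators without linear terms. If the quadratic parts of the relators lie in $\Omega$, then $G$ is rigid, whatever their higher-order terms are.*

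By Gromov's polynomial growth theorem, a finitely generated group quasi-isometric to any of these groups $G$ is virtually a lattice in $G$. We do not prove the conjecture in general.

**Method.** Baldi and Rosa [BR] obtain global estimates for primitives of closed forms on the Cartan group by inverting Rockland operators. Estimates of this kind define quasi-isometry invariants [PR]. They rely on dilations, however, and Carnot groups are already classified by Pansu's theorem.

We instead estimate primitives of the form $f^{-1}df$ attached to a quasi-isometry $f$. We pull this form back to a free nilpotent group, where the dilations can be chosen to suit the problem. Brackets that disappear in the cone then give heat-type Rockland operators, which control the primitives one coordinate at a time.

**Conventions.** The lower central series is denoted by $\gamma_k$. Lie algebra elements act as left-invariant vector fields, and we use one symbol for a homomorphism and its differential. A *$V$-line* is a curve $t\mapsto ge^{tV}$.

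A function is *slow* if it is $O((1+|g|)^\varepsilon)$ for every $\varepsilon>0$. Here $|g|$ may be the distance to $e$, a homogeneous norm, or $|\log g|$, since these are polynomially comparable. A form is slow if its coefficients in a left-invariant frame are slow.

A quasi-isometry $f:G\to H$ is at bounded distance from a smooth Lipschitz map. We always take $f$ smooth and Lipschitz, with $f(e)=e$.

We use Pansu's theorems in the following form. Identify the groups with their cones by splitting the lower central series. For any $g_i\in G$ and $L_i\to\infty$, a subsequence of the maps
$$p\mapsto\delta_{L_i}^{-1}\big(f(g_i)^{-1}f(g_i\,\delta_{L_i}p)\big)$$
converges locally uniformly to a *blow-down* $f_\infty:G_\infty\to H_\infty$. This is a bi-Lipschitz homeomorphism, with constant depending only on $f$. At almost every point it has a Pansu differential, which is a graded isomorphism.

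## 2. Reducing the Maurer–Cartan form

Let $f:G\to H$ be any smooth map with $f(e)=e$. The form $A=f^{-1}df$ satisfies
$$VA(W)-WA(V)=A([V,W])-[A(V),A(W)]\qquad(V,W\in\mathfrak g).\tag{2.1}$$
Say that $f$ is *reduced modulo* an ideal $\mathfrak a\subset\mathfrak h$ if $A$ is slow and $A\bmod\mathfrak a$ is a constant surjective linear map $\mathfrak g\to\mathfrak h/\mathfrak a$.

The first lemma is an averaging argument in the spirit of [Sh, AY].

**Lemma 2.1.** *If $f$ is reduced modulo $\mathfrak a$, there is a homomorphism $\mathfrak g\to\mathfrak h/[\mathfrak a,\mathfrak a]$ congruent to $A$ modulo $\mathfrak a$. If moreover $\mathfrak a\subset\gamma_2$ is abelian and $\dim G=\dim H$, then $G\cong H$.*

*Proof.* Consider the affine space of linear maps $\phi:\mathfrak g\to\mathfrak h/[\mathfrak a,\mathfrak a]$ congruent to $A$ modulo $\mathfrak a$. On this space the defect $\phi[\cdot,\cdot]-[\phi\,\cdot,\phi\,\cdot]$ is an affine function of $\phi$, so its image is closed.

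By polynomial growth there is a probability density $\chi$, supported in the ball of radius $S$, with $\int|d\chi|\le C/S$. By (2.1) and integration by parts, the defect of $\int\chi A$ is $O(S^{\varepsilon-1})$. Hence some $\phi$ has defect zero.

For the last assertion, a homomorphism into $\mathfrak h$ that is onto modulo $\gamma_2$ is onto. ∎

Let $f$ be reduced modulo $\mathfrak a$, and put $\mathfrak a'=[\mathfrak h,\mathfrak a]$. By Lemma 2.1 we can choose a homomorphism $\phi_0:\mathfrak g\to\mathfrak h/\mathfrak a'$ congruent to $A$ modulo $\mathfrak a$. Then
$$f\equiv\phi_0\cdot\exp v \pmod{\exp\mathfrak a'},\qquad v:G\to\mathfrak a/\mathfrak a'.\tag{2.2}$$
Since $\mathfrak a/\mathfrak a'$ is central, $dv\equiv A-\phi_0$, so $dv$ is slow.

**Lemma 2.2.** *Suppose that $v-\ell$ is slow for some homomorphism $\ell:G\to\mathfrak a/\mathfrak a'$, and that $\phi_0+\ell$ is surjective. Then some map $G\to H$ is reduced modulo $\mathfrak a'$. The surjectivity is automatic if $\mathfrak a\subset\gamma_2$.*

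*Proof.* Lift $v-\ell$ to $\tilde v:G\to\mathfrak a$ by a linear section. Both $\tilde v$ and $d\tilde v$ are slow. The Maurer–Cartan form of $f\exp(-\tilde v)$ is polynomial in $A$, $\tilde v$ and $d\tilde v$, so it is slow. Modulo $\mathfrak a'$ it equals $\phi_0+\ell$. A left translation restores the normalization at $e$. ∎

It remains to show, in suitable situations, that the primitive $v$ is linear up to a slow error.

## 3. Global estimates on free nilpotent groups

Let $\Gamma$ be a free nilpotent group of step $n=\dim H$, whose generators $V$ have positive rational weights $w(V)$. Let $\delta_R$ be the associated dilations and $|\cdot|$ a homogeneous norm. By Chow's theorem and homogeneity, each $h\in\Gamma$ is a product of boundedly many elements $e^{tV}$ with $|t|\le C|h|^{w(V)}$. We call a path made of segments of $V$-lines a *staircase*.

Let $\mathcal S_0$ be the space of Schwartz functions all of whose moments vanish. For $p\in\Gamma$ and dyadic $R\ge1$ put
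$$\langle F,\psi\rangle_{p,R}=\int_\Gamma F(p\,\delta_Rh)\,\psi(h)\,dh .$$
We write $a\lessapprox b$ if $a\le C_\varepsilon(R+|p|)^\varepsilon b$ for every $\varepsilon>0$.

Say that $F\in\mathcal B^\alpha$ if $|\langle F,\psi\rangle_{p,R}|\lessapprox R^\alpha$ for each $\psi\in\mathcal S_0$. Here $F$ is a tempered distribution, and **we allow $F$ to depend on $(p,R)$**. The following facts are immediate.

- The classes $\mathcal B^\alpha$ increase with $\alpha$, and all of them contain the polynomials.
- $V\mathcal B^\alpha\subset\mathcal B^{\alpha-w(V)}$.
- If $|F(p\,\delta_Rh)|\lessapprox R^\alpha(1+|h|)^C$, then $F\in\mathcal B^\alpha$. In particular, slow functions lie in $\mathcal B^0$.

**Lemma 3.1.** *Let $D_1,\dots,D_l$ be real homogeneous left-invariant differential operators of degrees $d_i>0$. Suppose they have no common nonzero smooth null vector in any nontrivial irreducible unitary representation. Then every $\psi\in\mathcal S_0$ can be written $\sum D_i^t\psi_i$ with $\psi_i\in\mathcal S_0$. Consequently, if $D_iF\in\mathcal B^{\alpha-d_i}$ for all $i$, then $F\in\mathcal B^\alpha$.*

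*Proof.* Choose $N_i\geq1$ so that $\mathcal R=\sum(D_i^tD_i)^{N_i}$ is homogeneous. Then $\mathcal R$ is a positive Rockland operator, so its heat kernel $k_t$ is Schwartz [FS, Theorem 4.25].

The function $\psi*k_t$ lies in $\mathcal S_0$. By Taylor expansion of $k_t$, it is $O(t^{-N})$ as $t\to\infty$, for every $N$ and in every Schwartz seminorm. Hence $\psi'=\int_0^\infty\psi*k_t\,dt$ lies in $\mathcal S_0$, and $\mathcal R\psi'=\psi$. This gives the decomposition. Finally,
$$\langle F,\psi\rangle_{p,R}=\sum R^{d_i}\langle D_iF,\psi_i\rangle_{p,R}.\qquad∎$$

When checking the hypothesis we use that Lie algebra elements are skew-symmetric on smooth vectors. In particular, a smooth vector killed by a power of $V$ is killed by $V$.

Fix a Schwartz function $\varphi$ with integral $1$ and all higher moments zero. Put $U^R(p)=\langle U,\varphi\rangle_{p,R}$ for $R\ge1$, and set $U^{1/2}=U$. Note that $P^R=P$ for polynomials $P$.

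Let $\rho$ be a representation of $\Gamma$ on a space $E$ of dimension at most $n$, with basis $(e_i)$. Let $\alpha_i\ge0$ be numbers such that, for every generator $V$,
$$\rho(V)_{il}=0\quad\text{unless}\quad\alpha_l\le\alpha_i-w(V).$$
The connection $\nabla_V=V+\rho(V)$ is flat, and its parallel sections are polynomial. The next lemma is our global Poincaré estimate.

**Lemma 3.2.** *Let $U:\Gamma\to E$ be smooth. Suppose that $\nabla_VU$ is slow for each generator $V$, and that $U_i\in\mathcal B^{\alpha_i}$ for each $i$. Then there is a polynomial map $P$ with $P(e)=0$ such that:*

*(a) For each generator, $\nabla_VP$ is a constant $c_V$, and $(c_V)_i=0$ whenever $\alpha_i\ge w(V)$.*

*(b) After replacing $U$ by $U-P$, for all dyadic $R\ge\frac12$,*
$$|(U^R-U^{2R})_i(p)|\lessapprox R^{\alpha_i},\qquad|(\nabla_VU^R)_i(p)|\lessapprox R^{\alpha_i-w(V)}.\tag{3.1}$$

*(c) If $Q$ is the parallel section with $Q(p)=U^R(p)$, then*
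$$|(U^R-Q)_i(p\,\delta_Rh)|\lessapprox R^{\alpha_i}(1+|h|)^C.\tag{3.2}$$

*Proof.* Integrate $\nabla U$ along a staircase. At the point $ph$, the section $U$ differs from the parallel section through $U(p)$ by $O((1+|p|)^\varepsilon(1+|h|)^C)$. So $U$ has polynomial growth. Since smoothing fixes parallel sections, $U-U^1$ and $\nabla_VU^1$ are slow.

For $R\ge1$, both $U^R-U^{2R}$ and $R^{w(V)}V(U^R-U^{2R})$ have the form $\langle U,\psi\rangle_{p,R}$ with fixed $\psi\in\mathcal S_0$. This gives the first estimate in (3.1), and also
$$|(\nabla_VU^R-\nabla_VU^{2R})_i(p)|\lessapprox R^{\alpha_i-w(V)}.$$
If $\alpha_i\ge w(V)$, summing over the scales from $1$ to $R$ gives the second estimate.

If $\alpha_i<w(V)$, then $(\nabla_VU^R)_i$ converges as $R\to\infty$ to a slow function $(c_V)_i$, with error $\lessapprox R^{\alpha_i-w(V)}$. By polynomial growth, all left-invariant derivatives of $U^R$ of sufficiently high degree tend to $0$ locally uniformly. So $(c_V)_i$ is a polynomial. Being slow, it is constant.

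Set the other components of $c_V$ equal to zero. Since $\Gamma$ is free, the nilpotent maps $(u,t)\mapsto(\rho(V)u-tc_V,0)$ define a representation on $E\oplus\mathbb R$. Let $(P,1)$ be its parallel section through $(0,1)$. Then $\nabla_VP=c_V$, which proves (a) and (b).

In the basis $R^{\alpha_i}e_i$, the nilpotent operators $R^{w(V)}\rho(V)$ are bounded and $|R^{w(V)}\nabla_VU^R|\lessapprox1$. Integrating along a staircase gives (c). ∎

**Corollary 3.3.** *Let $\pi:\Gamma\to G$ be a homomorphism sending some of the generators to a basis of $\mathfrak g/\gamma_2$. Let $v:G\to\mathbb R$ be smooth, with $dv$ slow and $v\circ\pi\in\mathcal B^0$. Then $v$ is a homomorphism plus a slow function.*

*Proof.* Apply Lemma 3.2 with $E=\mathbb R$ and $\alpha=0$. Then $P$ is a homomorphism. By (3.1), and by (3.2) at $p=e$, the function $v\circ\pi-P$ is slow. Now restrict to the subgroup generated by the chosen generators. It has the same abelianization as $G$, and it maps onto $G$ with a polynomial section. ∎

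Quadratic terms will be handled by the identity behind Young integration and paraproducts. If $\omega$ is an invariant skew bilinear map on $E$, then any two sections $S,S'$ satisfy
$$\omega(S,\nabla S)-\omega(S',\nabla S')=\omega(S-S',\nabla S+\nabla S')+d\,\omega(S',S).\tag{3.3}$$

## 4. Filiform groups: the first coordinate

In a filiform algebra of dimension $n\ge4$, the centralizer $\mathfrak m$ of $\gamma_2/\gamma_4$ is an ideal of codimension one. Put $\mathfrak a_1=\mathfrak m$ and $\mathfrak a_k=\gamma_k$ for $k\ge2$.

Call $X$ *regular* if $[X,\mathfrak a_i]\not\subset\mathfrak a_{i+2}$ for $1\le i\le n-2$. This excludes finitely many hyperplanes containing $\gamma_2$. For regular $X$, the map $\operatorname{ad}X$ is a single Jordan block on $\mathfrak m$. Hence the $\mathfrak a_k$ are the only ideals contained in $\mathfrak m$.

Let $f:G\to H$ be a quasi-isometry of filiform groups. Let $x$ and $x'$ be characters of $\mathfrak g$ and $\mathfrak h$ whose kernels are the respective ideals $\mathfrak m$. Let $y'$ be a character of $\mathfrak h$ independent of $x'$. Put
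$$\xi=x'\circ f,\qquad\eta=y'\circ f.$$

**Proposition 4.1.** *There is $a\ne0$ such that $\xi-ax$ is slow.*

We need a form of the Mautner phenomenon. Call a function $u$ *uniformly continuous* if $\|h\|:=\sup_p|u(ph)-u(p)|$ tends to $0$ as $h\to e$.

**Lemma 4.2.** *Let $u$ be uniformly continuous on a nilpotent Lie group. The set $\mathfrak k$ of all $V$ such that $u$ is constant on $V$-lines is an ideal.*

*Proof.* The set $\mathfrak k$ is the Lie algebra of the closed subgroup $\{\|h\|=0\}$. After dividing by the largest ideal contained in $\mathfrak k$, we may assume that $\mathfrak k$ has no nonzero central element.

Suppose $\mathfrak k\ne0$. Take $0\ne V\in\mathfrak k\cap\gamma_i$ with $i$ maximal. Since $\operatorname{ad}V$ is nonzero and nilpotent, there is $T$ with $Z=[V,T]\ne0$ and $[V,Z]=0$. Then $e^{tV}e^{sT/t}e^{-tV}\to e^{sZ}$ as $t\to\infty$, so $\|e^{sZ}\|=0$. Thus $Z\in\mathfrak k\cap\gamma_{i+1}$, a contradiction. ∎

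*Proof of Proposition 4.1.* Fix a regular $X\in\mathfrak g$ with $x(X)=1$, and fix $Y\in\mathfrak m\setminus\gamma_2$. Define the Lipschitz function
$$\sigma(L)=\sup\{|\xi(ge^{tY})-\xi(g)|:\ g\in G,\ |t|\le L\}.$$

**Step 1: ordinary blow-downs** (compare [Xi]). Graded isomorphisms preserve the line $\mathfrak m/\gamma_2$. So every blow-down $f_\infty$ maps $Y$-lines to the corresponding lines in $H_\infty$. Along $Y$-lines, therefore, $x'\circ f_\infty$ is constant and $y'\circ f_\infty$ is bi-Lipschitz.

By Lemma 4.2, $x'\circ f_\infty$ is a function of $x$. The same argument applies to $f_\infty^{-1}$, so this function is bi-Lipschitz. By compactness, $\sigma(L)=o(L)$, and there are $\kappa,t_0>0$ such that
$$|\xi(ge^{tX})-\xi(g)|\ge\kappa|t|,\qquad|\eta(ge^{tY})-\eta(g)|\ge\kappa|t|\qquad(g\in G,\ |t|\ge t_0).\tag{4.1}$$

The algebra $\mathfrak h/\gamma_4$ is the Engel algebra. Pulling back its invariant forms gives bounded $1$-forms $\theta,\theta'$ on $G$ with $d\theta=-d\xi\wedge d\eta$ and $d\theta'=-d\xi\wedge\theta$. Hence, for every constant $c$, the forms
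$$(\xi-c)\,d\eta+\theta,\qquad(\xi-c)^2d\eta+2(\xi-c)\theta+2\theta'\tag{4.2}$$
are closed.

**Step 2: anisotropic blow-downs.** We claim that
$$\sigma(L)=O(L^\alpha)\quad\text{as }L\to\infty,\text{ for every }\alpha>0.\tag{4.3}$$
We use a scaling argument in the style of [Si]. Suppose that $0<\alpha<\beta\le1$, that $\sigma(L)=o(L^\beta)$, and that $\sigma(L)/L^\alpha$ is unbounded. We shall reach a contradiction in two cases: when $(\alpha,\beta)=(\frac34,1)$, and when $\beta<1$. The first case gives $\sigma(L)=O(L^{3/4})$. The second, with $\beta=\frac78$, then gives (4.3).

Let $L_i$ maximize $\sigma(L)/(L^\alpha+L^\beta/i)$ over $L>0$, and put $R_i=\sigma(L_i)$. The maxima tend to infinity. Therefore
$$L_i\to\infty,\qquad R_i/L_i^\alpha\to\infty,\qquad R_i/L_i\to0,\qquad\sigma(tL_i)\le\max(t^\alpha,t^\beta)R_i .$$
Choose $g_i$ and $|t_i|\le1$ with $|\xi(g_ie^{t_iL_iY})-\xi(g_i)|\ge R_i/2$.

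Let $\Gamma$ be free nilpotent on $X,Y$, with dual characters $x,y$. Define $\pi_i:\Gamma\to G$ by $X\mapsto R_iX$ and $Y\mapsto L_iY$. Put
$$\xi_i(p)=\frac{\xi(g_i\pi_ip)-\xi(g_i)}{R_i},\qquad\eta_i(p)=\frac{\eta(g_i\pi_ip)-\eta(g_i)}{L_i}.$$
Estimating along staircases shows that these functions are uniformly equicontinuous. A subsequence converges locally uniformly to uniformly continuous functions $\xi_*,\eta_*$ with the following properties.

- Along $X$-lines, $\xi_*$ is bi-Lipschitz with uniform constants.
- We have $|\xi_*(pe^{tY})-\xi_*(p)|\le\max(|t|^\alpha,|t|^\beta)$, and $\xi_*$ is not constant on $e^{\mathbb RY}$.
- The function $\eta_*$ is constant on $X$-lines and bi-Lipschitz on $Y$-lines. By Lemma 4.2, $\eta_*=\lambda(y)$ with $\lambda$ bi-Lipschitz.

A closed staircase in $\Gamma$ maps under $g_i\pi_i$ to a loop of length $O(L_i)$, on which $\xi-\xi(g_i)=O(R_i)$. By (4.2), $\oint\xi_i^k\,d\eta_i=O(1/R_i)$ for $k=1,2$. Hence $\oint\xi_*^k\,d\eta_*=0$. Integration along staircases thus defines continuous functions $q_1,q_2$ with
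$$Xq_k=0,\qquad Yq_k=\lambda'(y)\,\xi_*^k$$
in the sense of distributions.

**Step 3: the limit is affine.** Since $Xq_1=0$, we have $X^nYq_1=((\operatorname{ad}X)^nY)q_1=0$. As $\lambda'\ne0$ almost everywhere, $\xi_*$ is polynomial on almost every $X$-line. Being continuous, and Lipschitz along these lines, it is affine on all of them.

Its slope $a(p)=\xi_*(pe^X)-\xi_*(p)$ is bounded, nonzero, uniformly continuous and constant on $X$-lines. By Lemma 4.2, $a=a(y)$.

Define words $w_0=e^{sX}$ and $w_{l+1}=e^{tY}w_le^{-tY}w_l^{-1}$. The word $w_n$ spells a closed staircase. Adding the increments of $\xi_*$ along it gives $s\,\Delta_t^na(y)=O(1)$ as $s\to\infty$, where $\Delta_t$ is the difference operator of step $t$. So $\Delta_t^na=0$, and the bounded function $a$ is constant. Lemma 4.2 now gives $\xi_*=ax+c(y)$, with $c(0)=0$ and $c\not\equiv0$.

If $Xq=0$ and $Yq=K(x,y)$, the binomial expansion of $(\operatorname{ad}Y)^N$ gives
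$$((\operatorname{ad}Y)^NX)\,q=-\partial_x\partial_y^{N-1}K.\tag{4.4}$$
Take $N=n$, so that the left side vanishes. For $q_1$, this shows that $\lambda$ is a polynomial, so $\lambda(y)=by$ with $b\ne0$. For $q_2$, it shows that $c$ is a polynomial. If $\beta<1$, this contradicts $|c(y)|\le\max(|y|^\alpha,|y|^\beta)$.

If $(\alpha,\beta)=(\frac34,1)$, we get $c(y)=c_1y$ with $c_1\ne0$. Put $T=[Y,[X,Y]]$. By (4.4) with $N=2$,
$$q_2(e^T)-q_2(e)=2abc_1\ne0 .$$
In $\mathfrak g$, however, $T\in\gamma_4$. So $\pi_i(e^T)$ lies at distance $O((L_i^2R_i)^{1/4})=o(R_i)$ from $e$. The image of a staircase from $e$ to $e^T$ can therefore be closed up by a path of length $o(R_i)$. On that path the second form in (4.2), with constant $\xi(g_i)$, has integral $o(R_i^3)=o(L_iR_i^2)$. Hence $q_2(e^T)=q_2(e)$. This contradiction proves (4.3).

**Step 4: averaging over $M=\exp\mathfrak m$.** The vectors $\operatorname{Ad}(e^{lX})Y$, $0\le l\le n-2$, span $\mathfrak m$. So each $z\in M$ is a product of boundedly many elements $e^{lX}e^{sY}e^{-lX}$, with $|s|$ polynomially bounded in $|z|$. Put $\xi_0(t)=\xi(e^{tX})$. By (4.3), the function $\xi-\xi_0\circ x$ is slow. It remains to prove that $\xi_0$ is linear up to a slow error.

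Let $r$ be large and $S=r^{4n+4}$. Take a probability density $\chi$ on $M$, supported in the ball of radius $S$, with $\int|d\chi|\le C/S$. For $|t|\le r^2$ put
$$\langle F\rangle(t)=\int_MF(ze^{tX})\chi(z)\,dz .$$
For $V\in\mathfrak m$ we have
$$\tfrac d{dt}\langle VF\rangle=\langle[X,V]F\rangle+\langle VXF\rangle,\qquad|\langle VXF\rangle|\le Cr^{2n}S^{-1}\sup|XF| .$$
The inequality comes from integrating by parts on $M$ along $\operatorname{Ad}(e^{tX})V$. The supremum is taken over the region of integration.

Apply this to $F=\eta$ and to a primitive $F=q$ of $\xi\,d\eta+\theta$. In both cases $\sup|XF|=O(r^2)$. Since $(\operatorname{ad}X)^n=0$, repeated integration shows that $\langle Y\eta\rangle$ and $\langle Yq\rangle$ are within $O(1/r)$ of polynomials of degree less than $n$ on $[-r^2,r^2]$.

The function $\langle Y\eta\rangle$ is bounded. By Markov's inequality for polynomials, it equals $b_r+O(1/r)$ on $[-r,r]$, where $b_r=\langle Y\eta\rangle(0)$. By (4.1) and continuity, $\eta(ze^{t_0Y})-\eta(z)$ has constant sign and modulus at least $\kappa t_0$. Its $\chi$-average is $t_0b_r+O(1/S)$, so $|b_r|\ge\kappa/2$. On $[-r,r]$ we also have
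$$\langle Yq\rangle=\langle\xi\,Y\eta\rangle+O(1)=b_r\,\xi_0+O(r^\varepsilon).$$

Thus $\xi_0=P_r+O(r^\varepsilon)$ on $[-r,r]$ for a polynomial $P_r$ of degree less than $n$. The coefficient of $t^l$ in $P_r-P_{2r}$ is $O(r^{\varepsilon-l})$. Summing over dyadic $r$ shows that $\xi_0$ is a polynomial plus a slow function. The Lipschitz bound and (4.1) force this polynomial to have degree exactly one. ∎

Choose $X'\in\mathfrak h$ with $x'(X')=1$ and $y'(X')=0$. By Proposition 4.1,
$$f_1=f\exp\big(-(\xi-ax)X'\big)$$
is reduced modulo $\mathfrak a_1$, and $y'\circ f_1=\eta$.

## 5. Filiform groups: the remaining coordinates

**Proposition 5.1.** *Let $G,H$ be as in Section 4, with $H$ not a Carnot group. Let $f$ now be a map reduced modulo $\mathfrak a=\mathfrak a_k$, with $f=f_1$ if $k=1$. If $\mathfrak a$ is not abelian, then some map is reduced modulo $\mathfrak a_{k+1}$.*

*Proof.* Take $\phi_0$ and $v$ as in (2.2). For $k\ge2$ the homomorphism $\phi_0$ is surjective. For $k=1$ its target is abelian, and we choose it surjective. We shall prove that $v$ is a homomorphism $\ell$ plus a slow function. Lemma 2.2 then applies: for $k=1$, the surjectivity of $\phi_0+\ell$ follows from (4.1).

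Choose generators $X,Y$ of $\mathfrak g$ such that $\phi_0X$ has a regular lift $X'\in\mathfrak h$. Choose $W\in\mathfrak a_k(\mathfrak g)\setminus\mathfrak a_{k+1}(\mathfrak g)$. For $k=1$, let $W$ be the vector called $Y$ in (4.1).

**Step 1: algebra.** Write $[\mathfrak a,\mathfrak a]=\mathfrak a_{k+j}$, and pass to $\mathfrak h/\mathfrak a_{k+j+1}$. This does not change $v$. Now $\mathfrak a$ has a basis $e_i=(\operatorname{ad}X')^ie_0$, $0\le i\le j$, with $e_j$ central. Its bracket is
$$[u,u']=\omega(u,u')\,e_j,$$
where $\omega$ is a nonzero $\mathfrak h$-invariant skew form on $E=\mathfrak a/\mathbb Re_j$.

Invariance gives $\omega(e_i,e_l)=(-1)^i\omega(e_0,e_{i+l})$. Let $m$ be maximal with $\omega(e_0,e_m)\ne0$. Then $1\le m<j$, and $\omega(e_i,e_l)=0$ for $i+l>m$. We claim that
$$d:=j-m\ge2.\tag{5.1}$$

If $k\ge2$, then $[e_0,e_m]\in\gamma_{2k+m}$, so $d\ge k$.

Let $k=1$. Vergne's classification of filiform Carnot algebras [Ve] gives $[\mathfrak m,\mathfrak a_i]\subset\mathfrak a_{i+2}$ for $i\ne n-2$. So (5.1) holds unless $j=m+1=n-2$. In that case no quotient was taken, and $\omega$ is symplectic on $E=\operatorname{span}(e_0,\dots,e_m)$. After subtracting an element of $E$ from $X'$, we may assume that $\operatorname{ad}X'$ preserves $E$. It acts there as a single Jordan block $J\in\mathfrak{sp}(E)$.

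By the Jacobson–Morozov theorem there is $T\in\mathfrak{sp}(E)$ with $[T,J]=2J$ and eigenvalues $-m,-m+2,\dots,m$. Define a derivation of $\mathfrak h$ to be $1$ on $X'$, $(T+m+2)/2$ on $E$, and $m+2$ on $e_j$. It gives a Carnot grading, contrary to hypothesis. This proves (5.1).

**Step 2: the equation.** Let $\Gamma$ be free nilpotent on three generators $X,Y,W$, with weights
$$w(X)=1,\qquad w(Y)=\tfrac12,\qquad w(W)=d .$$
Let $\pi:\Gamma\to G$ be the obvious homomorphism. Lift $\phi_0\pi$ to a homomorphism $\phi:\Gamma\to H$ with $\phi X=X'$. Then $\phi W\in\mathfrak a$, and
$$f\circ\pi=\phi\cdot\exp U,\qquad U=\sum_{i=0}^ju_ie_i,\qquad u_0=v\circ\pi .$$
The map $U$ has polynomial growth, because $A$ is slow.

Put $\nabla_V=V+\operatorname{ad}\phi V$. Since $\mathfrak a$ has step two,
$$A(\pi V)-\phi V=\nabla_VU-\tfrac12[U,\nabla_VU].$$
Let $\bar U$ be the image of $U$ in $E$. We obtain
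$$\nabla_V\bar U\ \text{ is slow},\qquad(\nabla_VU)_j=\tfrac12\omega(\bar U,\nabla_V\bar U)+\text{slow}.\tag{5.2}$$

**Step 3: a linear estimate.** For $i<j$, (5.2) says that $Xu_i+u_{i-1}$ and $Wu_i$ are slow, where $u_{-1}=0$. It also says that $Yu_i$ is a linear combination of $u_0,\dots,u_{i-1}$ plus a slow function.

Hence $X^ju_{j-1}$, $Y^ju_{j-1}$ and $Wu_{j-1}$ lie in $\mathcal B^0$. The three operators have degree at most $j$, so Lemma 3.1 gives $u_{j-1}\in\mathcal B^j$. Applying $X$ repeatedly, we get
$$u_i\in\mathcal B^{1+i}\qquad(0\le i<j).\tag{5.3}$$

Apply Lemma 3.2 to $\bar U$ with $\alpha_i=1+i$. Then $c_X=c_Y=0$. Redefine $\phi$ by adding a lift of $c_W$ to $\phi W$. This leaves the connection on $E$ unchanged and replaces $\bar U$ by $\bar U-P$. Now (5.2) and (5.3) still hold, $\bar U$ satisfies (3.1) and (3.2), and $u_0-v\circ\pi$ is a polynomial.

We claim that the $e_0$-component $\mu$ of the new $\phi W$ is nonzero. By (3.1) with $R^d\asymp t$, we have $u_0(e^{tW})=O(t^{1/d+\varepsilon})=o(t)$. So $\mu$ is the limit of the $e_0$-component of $t^{-1}\log f(e^{tW})$.

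For $k=1$, this limit is nonzero by (4.1). For $k\ge2$, the element $e^{tW}\in G$ has length $O(t^{1/k})$ and $dv$ is slow, so $v(e^{tW})=o(t)$. The limit is then $\phi_0W$. This is nonzero because $\phi_0$ is surjective and so maps $\gamma_k/\gamma_{k+1}$ onto $\gamma_k/\gamma_{k+1}$.

**Step 4: removing the quadratic term.** Fix $(p,R)$. Apply (3.3) to consecutive members of the sequence
$$\bar U=\bar U^{1/2},\ \bar U^1,\ \bar U^2,\ \dots,\ \bar U^R,\ Q,$$
where $Q$ is the parallel section in (3.2). Summing gives
$$\omega(\bar U,\nabla_V\bar U)=VN+\sum\omega(S-S',\nabla_VS+\nabla_VS'),$$
with a function $N$ of polynomial growth that depends on $(p,R)$.

Recall that $\omega(e_i,e_l)=0$ for $i+l>m$. By (3.1) and (3.2), the term at scale $r$, evaluated at $p\,\delta_Rh$, is
$$\lessapprox r^{m+2-w(V)}(1+|h|)^C .$$
By (5.1) we have $m+2\le j$. Also $w(V)\le j$, and there are $O(1+\log R)$ terms. So the sum lies in $\mathcal B^{j-w(V)}$.

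Put $F=u_j-N/2$ and $\tilde U=\sum_{i<j}u_ie_i+Fe_j$. Then for $V=X,Y,W$,
$$(\nabla_V\tilde U)_j\in\mathcal B^{j-w(V)},\qquad(\nabla_V\tilde U)_i\in\mathcal B^0\quad(i<j).\tag{5.4}$$
Let $Z=[X,W]$. Since $\nabla_Z=[\nabla_X,\nabla_W]$ and $j-d-1=m-1\ge0$, it follows that $(\nabla_Z\tilde U)_j\in\mathcal B^{m-1}$.

**Step 5: a heat operator.** From (5.4) for $X$, induction on $l$ gives
$$X^lF-(-1)^lu_{j-l}\in\mathcal B^{j-l}\qquad(1\le l\le j).\tag{5.5}$$
Put $c=\mu\,\omega(e_0,e_m)\ne0$. Then
$$(\nabla_W\tilde U)_j=WF+cu_m+\cdots,\qquad(\nabla_Z\tilde U)_j=ZF-cu_{m-1}+\cdots .$$
The omitted terms are linear combinations of $u_i$ of smaller index. By (5.3) they lie in $\mathcal B^m$ and $\mathcal B^{m-1}$ respectively. With $c'=(-1)^dc$, (5.5) now yields
$$(W+c'X^d)F\in\mathcal B^{j-d},\qquad(Z+c'X^{d+1})F\in\mathcal B^{j-d-1}.$$

By (5.4), $YF$ is a linear combination of $u_0,\dots,u_{j-1}$ modulo $\mathcal B^{j-1/2}$. Since $Yu_i\in\mathcal B^i$ for $i<j$, we also get $Y^2F\in\mathcal B^{j-1}$.

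We check that these three operators satisfy the hypothesis of Lemma 3.1. Let $\zeta$ be a common smooth null vector. One of $d$ and $d+1$ is even, say equal to $2l$. Pair the corresponding equation with $\zeta$ and take real parts. Since $W$ and $Z$ are skew-symmetric, this gives $c'\|X^l\zeta\|^2=0$. So $X\zeta=0$, and then $W\zeta=Y\zeta=0$. In a nontrivial irreducible representation this forces $\zeta=0$.

Therefore $F\in\mathcal B^j$. By (5.5) with $l=j$, we get $u_0\in\mathcal B^0$, and so $v\circ\pi\in\mathcal B^0$. Corollary 3.3 completes the proof. ∎

*Proof of Theorem A.* Let $H$ be quasi-isometric to a filiform group $G$. By Pansu's theorem, $H$ is filiform of the same dimension, and $G\cong H$ if both are Carnot. Otherwise we may assume, by symmetry, that $H$ is not Carnot. Then $n\ge4$, and $\mathfrak a_1\subset\mathfrak h$ is not abelian, since otherwise $\mathfrak h$ would be the model filiform algebra, which is Carnot.

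Start with $f_1$ and apply Proposition 5.1 repeatedly. We reach a map reduced modulo an abelian ideal $\mathfrak a_k$ with $k\ge2$. Lemma 2.1 gives $G\cong H$. ∎

*Proof of Corollary B.* In dimension at most five, the only non-Carnot algebras are $\mathfrak l_{5,5}$ and $\mathfrak l_{5,6}$, with cones $\mathfrak l_{5,3}$ and $\mathfrak l_{5,7}$ [Co]. Sauer's theorem separates $\mathfrak l_{5,5}$ from $\mathfrak l_{5,3}$: the products of degree-two classes span spaces of dimension $2$ and $1$ respectively. Theorem A separates the other pair. ∎

## 6. Generic groups

In this section, $\Gamma$ is free nilpotent on a basis of $\mathfrak v_1$, with all weights equal to $1$. The next lemma is a version of the rank-one criterion for finite type [Ot, DR].

**Lemma 6.1.** *Assume condition (ii) of Theorem C for a given $k$. Let $l\in GL(\mathfrak v_1)$, and let $u:\Gamma\to\mathfrak v_k$ and $F:\Gamma\to\mathfrak v_{k+1}$ be smooth maps of polynomial growth. Put $\mathcal E_V=VF+[lV,u]$. Then for every $\psi\in\mathcal S_0$ and every $K$,*
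$$|\langle u,\psi\rangle_{p,R}|\le C\sum_V\int|\mathcal E_V(p\,\delta_Rh)|\,(1+|h|)^{-K}dh .$$
*The constant $C=C(\psi,K,l)$ is locally bounded in $l$.*

*Proof.* By changing the free generators we may take $l=\mathrm{id}$. Let $\mathcal M$ be the graded left module over the complex enveloping algebra of $\Gamma$ with generators $\mathfrak v_{k+1}^*$ in degree $0$ and $\mathfrak v_k^*$ in degree $1$, and with relations
$$V\lambda+\lambda\circ\operatorname{ad}V=0\qquad(\lambda\in\mathfrak v_{k+1}^*,\ V\in\mathfrak v_1).$$
We show that $\mathcal M$ is finite-dimensional.

The quotient $\mathcal M/\gamma_2\mathcal M$ is a module over a polynomial ring. Its fibre at a complex covector $\zeta$ is dual to the space of complex pairs $(u,F)$ with $\zeta(V)F+[V,u]=0$ for all $V$. By (ii), this space is zero for $\zeta\ne0$. So the quotient is finite-dimensional, by the Nullstellensatz.

Now descend from $\gamma_2$ to $0$ through graded ideals $\mathfrak i=\mathfrak i'\oplus\mathbb RZ$, with $Z$ homogeneous and central modulo $\mathfrak i'$. Put $\mathcal N=\mathcal M/\mathfrak i'\mathcal M$, and suppose that $\mathcal N/Z\mathcal N$ is finite-dimensional. By the graded Nakayama lemma, $\mathcal N$ is finitely generated over $\mathbb C[Z]$. On the finite-dimensional module $\mathcal N/(Z-1)\mathcal N$, the element $Z$ acts as the identity. It also has trace zero, being a sum of commutators. So this module vanishes. Hence $\mathcal N$ is torsion over $\mathbb C[Z]$, and thus finite-dimensional.

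It follows that $\mathcal M$ vanishes in some degree $N+1$. This means that every horizontal derivative of $u$ of order $N$ is a fixed linear combination of horizontal derivatives of order $N$ of the $\mathcal E_V$.

By Lemma 3.1, $\psi$ is a sum of horizontal derivatives of order $N$ of Schwartz functions. Move these derivatives onto $u$, substitute, and move the derivatives back. The powers of $R$ cancel, and the estimate follows. ∎

*Proof of Theorem C.* We may assume $s\ge3$, since groups of step at most two are Carnot. Let $f:G\to H$ be a quasi-isometry, and identify the two cones. Let $\pi:\Gamma\to G$ lift the chosen basis of $\mathfrak v_1$.

**The first layer.** Modulo $\gamma_3$, write $f\circ\pi=\exp(\xi+\zeta)$ with $\xi\in\mathfrak v_1$ and $\zeta\in\mathfrak v_2$. The functions $V\xi$ and $V\zeta-\frac12[\xi,V\xi]$ are bounded.

Let $\nabla$ denote the horizontal gradient. For dyadic $r,R\ge1$ put
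$$v_r=\xi^r-\xi^{2r},\qquad\tau(r)=\sup_\Gamma\big(|v_r|+r|\nabla v_r|+r^2|\nabla^2v_r|\big),\qquad\kappa(R)=R\sum_{r\ge R}\frac{\tau(r)}{r^2}.$$
Then $|\nabla^2\xi^R|\le\kappa(R)/R$.

By (i), all blow-downs are affine. By compactness, $\tau(r)=o(r)$. For the same reason, when $R$ is large the maps $l:V\mapsto V\xi^R(p)$ lie in a fixed compact subset of $GL(\mathfrak v_1)$.

Fix such $(p,R)$. Let $a$ be the affine function with the same value and horizontal gradient as $\xi^R$ at $p$, and put $u=\xi-a$. At the point $p\,\delta_Rh$, for $1\le r\le R$,
$$|u^R|\le CR\kappa(R)|h|^2,\qquad|\nabla u^r|\le C\kappa(R)|h|+\sum_{r\le r'<R}\frac{\tau(r')}{r'} .$$
We have
$$[\xi,V\xi]=[a,Va]+V[a,u]-2[lV,u]+[u,Vu].$$
Since $\Gamma$ is free, $[a,Va]=VP$ for a polynomial $P$ independent of $V$.

Expand $[u,Vu]$ using (3.3) along the sequence $u,u^1,u^2,\dots,u^R$, and absorb all exact terms into $\zeta$. We obtain $F$ with
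$$VF+[lV,u]=O(1)+\tfrac12\sum_{1\le r<R}[v_r,Vu^r+Vu^{2r}]+\tfrac12[u^R,Vu^R].$$
Lemma 6.1 gives $|\langle\xi,\psi\rangle_{p,R}|\le C_\psi\Theta(R)$ for every $\psi\in\mathcal S_0$, where
$$\Theta(R)=1+\sum_{r<R}\tau(r)\Big(\kappa(R)+\sum_{r\le r'<R}\frac{\tau(r')}{r'}\Big)+R\kappa(R)^2 .$$
In particular, $\tau(R)\le C\Theta(R)$.

For $0<\theta\le1$, put $\mu(r)=r^{1/4}+\theta r$ and $B=\sup\tau/\mu$, which is finite. Put $\epsilon(r)=\sup_{r'\ge r}\tau(r')/r'$, which tends to $0$. Then $\kappa(R)\le2\epsilon(R)$ and $R\kappa(R)\le2B\mu(R)$. Hence
$$\Theta(R)\le1+B\mu(R)\Big(\sum_{r<R}(r/R)^{1/4}\epsilon(r)\big(2+\log_2(R/r)\big)+4\epsilon(R)\Big).$$
The expression in parentheses tends to $0$ as $R\to\infty$, and it does not depend on $\theta$. So $B\le C+B/2$ with $C$ independent of $\theta$.

Letting $\theta\to0$ gives $\tau(r)=O(r^{1/4})$. Then $\Theta$ is bounded, so $\xi\in\mathcal B^0$. By Corollary 3.3, $f\bmod\gamma_2$ is a homomorphism plus a slow function. This homomorphism is surjective, because blow-downs are. By Lemma 2.2 with $\mathfrak a=\mathfrak h$, some map is reduced modulo $\gamma_2$.

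**The higher layers.** Suppose that $f$ is reduced modulo $\gamma_k$, where $2\le k\le s/2$. Take $\phi_0$ and $v$ as in (2.2). Lift $\phi_0\pi$ to $\phi:\Gamma\to H$, and write $f\circ\pi=\phi\cdot\exp U$. Modulo $\gamma_{k+2}$, write $U=(u,F)\in\mathfrak v_k\oplus\mathfrak v_{k+1}$, so that $u=v\circ\pi$.

The algebra $\gamma_k/\gamma_{k+2}$ is abelian. So $VU+[\phi V,U]\equiv A(\pi V)-\phi V$ modulo $\gamma_{k+2}$. In particular, $VF+[lV,u]$ is slow, where $l\in GL(\mathfrak v_1)$ is induced by $\phi$.

Lemma 6.1 gives $u\in\mathcal B^0$. By Corollary 3.3 and Lemma 2.2, some map is reduced modulo $\gamma_{k+1}$. Once $2k>s$, the ideal $\gamma_k$ is abelian, and Lemma 2.1 gives $G\cong H$. ∎

*Proof of Corollary D.* Let $q$ be the tuple of quadratic parts. Order the generators by $x_m>x_1>\dots>x_{m-1}$. For $q$ in a Zariski open set, linear combinations of the relators have leading words $x_mx_1,\dots,x_mx_r$, with terms of lowest degree taken as leading.

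These words do not overlap. By the diamond lemma [Be], the words avoiding them form a basis of the enveloping algebra truncated above degree $s$, compatibly with the degree filtration. This holds whatever the higher-order terms are. By the Poincaré–Birkhoff–Witt theorem, $\mathfrak g_\infty$ is therefore the $s$-step algebra presented by $q$, and its layers have dimensions independent of $q$.

*Condition (ii).* It fails exactly when some nonzero $v\in\mathfrak v_k\otimes\mathbb C$, with $k\le s/2$, commutes with a hyperplane of $\mathfrak v_1\otimes\mathbb C$. Since projective spaces are complete, (ii) is Zariski open in $q$. So it suffices to verify it for $q_i=[x_m,x_i]$.

For these relators, every nonzero $z\in\operatorname{span}(x_{r+1},\dots,x_{m-1})$ generates a free factor of the untruncated Lie algebra, and so has centralizer $\mathbb Cz$. This span has dimension at least three. Any hyperplane therefore contains two independent such $z$, which forces $v=0$.

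*Condition (i).* We use the theorem of Andreev, Vinberg and Elashvili [AVE]. It states that a representation of a complex semisimple group has finite generic stabilizer if, on each simple factor, the ratio of the trace form to the Killing form exceeds $1$. For $SL_m\times SL_r$ acting on $\Lambda^2\mathbb C^m\otimes\mathbb C^r$, the two ratios are
$$\frac{r(m-2)}{2m}>1,\qquad\frac{m(m-1)}{4r}>1 .$$
The representation has larger dimension than the group, so it has a nonconstant homogeneous invariant. Hence the stabilizer of a generic line is finite too.

For generic $q$, the graded automorphism group of $\mathfrak g_\infty$ is thus finite modulo dilations. It acts on $\mathfrak v_1$ by similarities for some inner product. Every bi-Lipschitz homeomorphism of $G_\infty$ is then $1$-quasiconformal, so it is smooth and conformal [CC]. Conformal maps of a Carnot group are affine unless the group is the Iwasawa group of a rank-one simple Lie group [CO]. Those groups have step at most two. So (i) holds, and Theorem C applies. ∎
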